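\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\Fas}[1]{\mathcal F^{\rm as}_{#1}\mathcal M}
\DeclareMathOperator{\sign}{sign}
\newcommand{\step}[2]{\medskip\noindent$\bullet$ \textbf{Step #1.}\quad #2\par\smallskip}

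\begin{document}

\title[Finite type invariants and Hodge classes]{Finite type 3-manifold invariants, the moduli space of curves and Hodge classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Heegaard splitting can be regarded as a path in the moduli space of curves between two totally degenerate curves. We prove that the degree $n$ coefficients of the suitably normalized LMO invariant are rational functions on the relative completion of the space of such paths, that they are Hodge classes of type $(n,n)$, and that the Galois group of $\Q$ rescales them by the $n$th power of the cyclotomic character. Conversely, the LMO invariant is the quotient map for the stable handlebody double cosets in the completed Torelli group. This gives the Hodge structure on the space of homology spheres asked for by Garoufalidis and Levine, and carries out the stable form of a program of Hain. As an application we construct $\ell$-adic Adams operations on homology spheres.
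\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Garoufalidis and Levine \cite{GL} proved that Ohtsuki's filtration on homology spheres is induced by the $I$-adic filtration of the Torelli group. The latter is the weight filtration of a mixed Hodge structure \cite{H1}. This suggests that finite type invariants belong to the algebraic geometry of the moduli space of curves. We confirm this by solving three problems.
\begin{itemize}
\item To put a Hodge structure on the space of homology spheres which is compatible with its filtration. This is Question 5 of \cite{GL}.
\item To describe the quotient of the completed Torelli group by the two handlebody groups, after stabilization. Hain \cite[Introduction]{H3} proposed such quotients as a source of finite type invariants, and pointed out the difficulty that the groups which act are not reductive.
\item To determine how the Galois group, which acts on the completed mapping class group, acts on invariants of 3-manifolds.
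\end{itemize}
Any splitting of the filtration could be declared to be a Hodge structure. So the real content of the first problem is to obtain one from the moduli space, and then to identify it. We will see that the Hodge decomposition is the invariant of Le, Murakami and Ohtsuki \cite{LMO}, which is defined by quite different means, namely surgery and the Kontsevich integral.

\subsection{Finite type invariants and the LMO invariant}\label{sub.fti}

All manifolds are oriented. Let $\M$ be the $\Q$-vector space on the integral homology spheres, an algebra under connected sum. Let $\Fas{*}$ be Ohtsuki's filtration and $\widehat\M$ the completion. Let $\T_{g,1}$ be the Torelli group of the standard genus $g$ Heegaard surface of $S^3$, relative to a disc, and let $S^3_t$ be the result of regluing by $t\in\T_{g,1}$. By \cite[Theorems 1 and 4 and section 2.3]{GL}, $\Fas{3n}$ is spanned by the images of the powers $(I\T_{g,1})^{2n}$ of the augmentation ideals.

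Let $\A=\prod_n\A_n$ be the algebra of closed trivalent graphs modulo the AS and IHX relations. The degree of a diagram is always half its number of vertices. We write $\cP_n\subset\A_n$ for the span of the connected graphs, $\theta\in\cP_1$ for the theta graph, and $\psi^u$ for multiplication by $u^n$ in degree $n$.

For a rational homology sphere $M$ let $Z(M)\in\A$ be the LMO invariant, in the normalization of \cite{BL}. It is multiplicative under connected sum, $\log Z(M)$ is a series of connected graphs, and $Z(-M)=\psi^{-1}Z(M)$. By Le's theorem \cite{Le}, $Z$ induces an isomorphism $\widehat\M\to\A$ which takes the closure of $\Fas{3n}$ onto $\A_{\ge n}$.

\subsection{Heegaard splittings from paths in moduli space}\label{sub.paths}

For $g\ge1$ let $X_g$ be the moduli stack over $\Q$ of triples $(C,x,\omega)$, where $C$ is a smooth projective curve of genus $g$, $x\in C$, and $\omega$ generates $\Lambda^gH^0(C,\Omega^1)$. Its fundamental group $\tG_g$ is the central extension of the pointed mapping class group induced by the universal cover $\widetilde{Sp}_{2g}(\R)$. The kernel $\T_g$ of $\tG_g\to\widetilde{Sp}_{2g}(\R)$ is the pointed Torelli group. Allowing $C$ to be stable gives a partial compactification of $X_g$ with normal crossing boundary.

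\begin{definition}
A \emph{degenerate base point} of $X_g$ is a $\Q$-rational tangential base point \cite{De,IN} at a stable triple $(C,x,\omega)$ of the following kind. The curve $C$ is made of projective lines glued at rational points. The form $\omega$ is $\pm\omega_0$, where $\omega_0$ is the wedge of a basis of the lattice of differentials with integer residues.
\end{definition}

Such a base point $v$ determines a surface $\Sigma_v$, which the vanishing cycles cut into planar pieces. So $\Sigma_v$ bounds a unique handlebody $H_v$ in which these cycles bound discs. They span a Lagrangian $L_v\subset H_1(\Sigma_v;\Z)$.

Let $\pi_{v,w}$ be the set of homotopy classes of paths from $v$ to $w$; we compose paths like maps. A path $p\in\pi_{v,w}$ gives a homeomorphism $\Sigma_v\to\Sigma_w$, and hence a Heegaard splitting
\[ M_p=H_v\cup_p(-H_w). \]
Let $\delta(p)$ be the determinant of the intersection pairing between $L_w$ and $pL_v$, in fixed bases of $L_w$ and $L_v$. Then $M_p$ is a rational homology sphere exactly when $\delta(p)\ne0$, and in that case $|\delta(p)|=|H_1(M_p;\Z)|$. The path also has a Maslov index $\mu(p)\in\Z$, see section \ref{sub.maslov}.

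Let $\Omega$ be the wheels element and $\varpi=\langle\Omega,\Omega\rangle\in\A$, see section \ref{sub.review}. The normalization of the LMO invariant that we need is
\begin{equation}\label{eq.zeta}
\zeta(p)=\varpi^{g}\,e^{-\mu(p)\theta/16}\,Z(M_p),\qquad z(p)=\log\zeta(p).
\end{equation}

\subsection{Algebraic functions of paths}\label{sub.functions}

Call a $\Q$-local system of finite rank on $X_g$ \emph{allowed} if its composition factors come from algebraic representations of $Sp_{2g}$. A function on $\pi_{v,w}$ is \emph{regular} if it is a matrix coefficient of parallel transport in an allowed local system. The regular functions form the coordinate ring $\cO(P_{v,w})$ of an irreducible affine scheme, the \emph{relative completion} of $\pi_{v,w}$, in which $\pi_{v,w}$ is Zariski dense.

By the work of Hain \cite{H2,H3}, $\cO(P_{v,w})$ carries a (limit) mixed Hodge structure, and $\mathrm{Gal}(\overline\Q/\Q)$ acts on $P_{v,w}\otimes\Q_\ell$. We recall this in the appendix. The function $\delta$ spans a copy of $\Q(g)$, so both structures extend to $\cO(P_{v,w})[1/\delta]$.

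\subsection{Statement of the results}

The first two theorems are the main ones.

\begin{theorem}\label{thm.rational}
For all $g\ge1$ and all degenerate base points $v,w$ of $X_g$, every coefficient of $\zeta$ lies in $\cO(P_{v,w})[1/\delta]$.
\end{theorem}

\begin{theorem}\label{thm.pure}
Let $f$ be a nonzero coefficient of degree $n$ of $\zeta$ or of $z$.
\begin{itemize}
\item[(a)] $f$ spans a Hodge substructure of $\cO(P_{v,w})[1/\delta]$ isomorphic to $\Q(-n)$.
\item[(b)] $f(\sigma p)=\chi_\ell(\sigma)^nf(p)$ for all $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ and all $p\in P_{v,w}(\Q_\ell)$ with $\delta(p)\neq0$. Here $\chi_\ell$ is the cyclotomic character.
\end{itemize}
\end{theorem}

\begin{remark}
The factor $\varpi^g$ cannot be left out. For a lens space with $\delta=c$, the formula of \cite{BL} shows that $\varpi Z$ is the product of $\psi^{1/c}\varpi$ and an exponential in $\theta$. This first factor is homogeneous in $c$, and its quotient by $\varpi$ is not.
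\end{remark}

The next two theorems say that the completions contain no other invariants.

\begin{definition}\label{def.add}
An \emph{additive algebraic invariant} is a family $f$ of elements of $\cO(P_{v,w})[1/\delta]$, one for each $g$, $v$ and $w$, with the following properties.
\begin{itemize}
\item $f(p)$ depends only on $\mu(p)$ and the isomorphism class of the Heegaard splitting.
\item $f$ is additive under connected sum of splittings, the indices being added.
\item For some $m$, we have $f(pa)=0$ for all $g$, all $p$ and all $a\in(I\T_g)^m$.
\end{itemize}
Let $\cI$ be the space of these invariants. The genus $g$ is one of them.
\end{definition}

For $f\in\cI$ and an integral homology sphere $M$, put $\bar f(M)=f(p)-f(p_0)$, where $p$ and $p_0$ are splittings of $M$ and of $S^3$ with the same genus and index.

\begin{theorem}\label{thm.all}
The space $\cI$ is the direct sum of $\Q g$ and the spaces $\cP_n^*$ of degree $n$ coefficients of $z$, for $n\ge1$. The map $f\mapsto\bar f$ identifies $\cI/\Q g$ with the space of additive finite type invariants of integral homology spheres.
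\end{theorem}

\begin{corollary}\label{cor.hodge}
There is a unique mixed Hodge structure on $\cI$ for which all the maps $\cI\to\cO(P_{v,w})[1/\delta]$ are morphisms. It induces a mixed Hodge structure on the algebra $\widehat\M=(\mathrm{Sym}(\cI/\Q g))^*$, in which $W_{-2n}$ is the closure of $\Fas{3n}$. This structure is split over $\Q$, and its unique splitting is the LMO invariant
\[ Z:\widehat\M\xrightarrow{\ \cong\ }\prod_n\A_n\otimes\Q(n). \]
\end{corollary}

Thus the decomposition of a finite type invariant into its homogeneous parts can be defined without links, associators or Kirby calculus.

Let $U^m_g$ be the Malcev completion of $\T_{g,1}/(\T_{g,1})_{m+1}$, where the subscript refers to the lower central series. Let $L^m_{g,\pm}\subset U_g^m$ be the Zariski closure of the group of elements of $\T_{g,1}$ which extend over the handlebody $H_\pm$ of the standard splitting of $S^3$.

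\begin{theorem}\label{thm.cosets}
For every field $\Bbbk$ of characteristic zero and every $m\ge0$, the map $t\mapsto\log Z(S^3_t)$ induces a bijection
\[ \varinjlim_g\ L^m_{g,+}(\Bbbk)\backslash U^m_g(\Bbbk)/L^m_{g,-}(\Bbbk)\ \longrightarrow\ \bigoplus_{1\le n\le m/2}\cP_n\otimes\Bbbk . \]
\end{theorem}

So the stable quotient is an affine space, and invariant functions separate all its points. (We use the completion of the Torelli group itself, rather than its central quotient as in \cite{H3}, in order to keep the Casson invariant.)

Finally, theorem \ref{thm.pure}(b) has a consequence whose statement involves no algebraic geometry.

\begin{theorem}\label{thm.adams}
Let $M$ be an integral homology sphere, $\ell$ a prime and $u\in\Z_\ell^\times$. There are integral homology spheres $M_j$ such that $Z(M_j)$ converges $\ell$-adically to $\psi^uZ(M)$ in every degree. In particular, if $f=\sum_nf_n$ is an integer valued finite type invariant with homogeneous parts $f_n$, then $\sum_nu^nf_n$ takes values in $\Z_\ell$.
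\end{theorem}

\begin{remark}
The closest earlier results are the following. In degree one, the relation between the Casson invariant and the Hodge bundle goes back to Morita \cite{Mo}, see also \cite{H1}. The LMO functor \cite{CHM} gives representations of the Torelli and Lagrangian subgroups; theorem \ref{thm.rational} concerns the whole mapping class group. For links in $S^3$, the Grothendieck--Teichm\"uller group acts on the Kontsevich integral by rescaling. This follows from a theorem of Le and Murakami \cite{LM} and was studied in \cite{KT,Fu}. It is the genus zero ingredient of our proof. The genus one ingredient is the surgery formula of Bar-Natan and Lawrence \cite{BL}.
\end{remark}

\subsection{Plan of the proof}

In section \ref{sec.rational} we show that $\zeta$ depends rationally on the exponent of a Dehn twist, and deduce theorem \ref{thm.rational} from the bounded generation of $Sp_{2g}(\Z)$.

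In section \ref{sec.pure} we prove both parts of theorem \ref{thm.pure} at once. We first show that the failure of the theorem is itself an invariant of 3-manifolds. We then compute this invariant on paths which stay near boundary strata of genus zero and one. These paths produce every 3-manifold.

Theorems \ref{thm.all} and \ref{thm.cosets} are proved in section \ref{sec.cosets}, and theorem \ref{thm.adams} in section \ref{sec.adams}. The appendix contains the facts that we use from Hodge and Galois theory.

\subsection{Questions}

Our results concern rational invariants and the completion $\widehat\M$. They say nothing about the kernel of $\M\to\widehat\M$, and they leave the following open.

\begin{question}
Do the operations of theorem \ref{thm.adams} extend to finite type invariants with torsion coefficients?
\end{question}

\begin{question}
Does theorem \ref{thm.cosets} hold without stabilization once $g$ is large compared with $m$? If not, the completion should yield invariants of Heegaard splittings.
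\end{question}

\section{The LMO invariant as a rational function}\label{sec.rational}

\subsection{A review of surgery formulas}\label{sub.review}

We follow \cite{BL}, and write $Z(L)$ for the Kontsevich integral of a framed link. Let $\Omega=\Omega_x=\exp\sum b_{2k}\omega_{2k}$, where $\omega_{2k}$ is the wheel with $2k$ legs and $\sum b_{2k}x^{2k}=\frac12\log\frac{\sinh(x/2)}{x/2}$. Put $\Omega_{x/q}=\psi^{1/q}\Omega$. The pairing $\langle\ ,\ \rangle$ glues all legs in all ways. The series $\varpi=\langle\Omega,\Omega\rangle$ is group-like and has no terms of odd degree.

The wheeling map $\Upsilon$ is a degree preserving algebra isomorphism from uni-trivalent diagrams to diagrams on a line, and the Kontsevich integral of the unknot is $\nu=\varpi^{-1}\Upsilon(\Omega)$, see \cite{BLT,BL}. Diagrams on a line act on a link component by connected sum. Let $C$ be the isolated chord.

The formal Gaussian integral $\int G$ of a group-like series $G$ of diagrams on $l$ circles is defined as follows. Symmetrize $G$, and write it as the product of an exponential of struts, with matrix $\frac12\Lambda$, and a series without struts. Then join the legs of the latter in pairs, using $-\Lambda^{-1}$. This is well defined if $\Lambda$ is invertible \cite[section 2.2]{BL}. Each junction lowers the degree by one and uses one entry of $\Lambda^{-1}$. Hence
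\begin{equation}\label{eq.scale}
\int\psi^uG=\psi^u\int G .
\end{equation}

Let $S(r)$ be the Dedekind symbol. We need two facts about it \cite{KM}. First, $S$ is odd and $S(1/k)=k+2/k-3\sign k$. Second, for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c\neq0$,
\begin{equation}\label{eq.rad}
S(a/c)=S(d/c)=\frac{a+d}c-R(\gamma),
\end{equation}
where the Rademacher function $R$ is an integer valued quasimorphism.

Let $L$ be an integrally framed link with $l$ components. Add meridians $m_j$ to some components, with surgery coefficients $-1/r_j$, where $r_j\in\Q$ has denominator $q_j$. Let $\Lambda$ be the linking matrix of $L$, with each $r_j$ added to the diagonal entry of the component carrying $m_j$. If $\Lambda$ is invertible, the surgered manifold satisfies
\begin{equation}\label{eq.BL}
Z(M)=\varpi^{l}\exp\Big(\frac{\theta}{48}\Big(3\sign\Lambda+\sum_jS(r_j)\Big)\Big)
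\int\nu^{\otimes l}Z(L)\prod_j\Upsilon(\Omega_x^{-1}\Omega_{x/q_j})\,e^{r_jC/2}.
\end{equation}
Here $\sign\Lambda$ is the signature, and the $j$th factor acts on the component carrying $m_j$.

When no component has two meridians, this is \cite[Theorem 1]{BL} together with the values $\varpi^{-1}e^{\mp\theta/16}$ of the integrals for the $\pm1$-framed unknots. The proof in \cite{BL} replaces a meridian by a Hopf chain, and shows that integrating over the chain produces the corresponding factor. Chains are attached by connected sum, and the integration can be done in stages. So several chains on one component contribute the product of their factors, which gives \eqref{eq.BL} in general.

We also use the following theorem of Massuyeau \cite{Ma2}. In a rational homology sphere, the alternating sum of $Z$ over $2n+1$ disjoint Lagrangian preserving surgeries vanishes in degrees $\le n$. Torelli twists on parallel surfaces are such surgeries.

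\subsection{The Maslov index and connected sums}\label{sub.maslov}

A point $(C,x,\omega)$ of $X_g$ assigns to each Lagrangian in $H_1(C;\R)$, with basis $l_1,\dots,l_g$, a \emph{phase}: the argument of $\big(\omega(l_1\wedge\dots\wedge l_g)/(2\pi i)^g\big)^2$. A real lift of the phase is a lift to the universal cover of the Lagrangian Grassmannian. At a degenerate base point $v$ the phase of $L_v$ is $0$, so $L_v$ has a preferred lift $\tilde L_v$.

We define $\mu(p)$ to be the Leray--Maslov index of $p\tilde L_v$ and $\tilde L_w$, normalized so that its coboundary is the signature of a triple of Lagrangians. Its overall sign is fixed in (M3). The following properties are standard \cite{CLM}.
\begin{itemize}
\item[(M1)] We have $\mu(p^{-1})=-\mu(p)$, $|\mu(pp')-\mu(p)-\mu(p')|\le g$, and $\mu(pt)=\mu(p)$ for $t\in\T_g$. If $\delta(p)\neq0$ then $\mu(p)\equiv g\bmod2$.
\item[(M2)] Suppose that a path $e$ from $w$ to $w'$ carries $L_w$ to $L_{w'}$, and that the phase makes $k$ turns on the way. Then $\mu(ep)=\mu(p)\pm2k$, with a universal sign. The central generator of $\tG_g$ has $k=2$.
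\item[(M3)] Let $D$ be the Dehn twist on a curve, with the handedness for which regluing by $D^k$ is $1/k$ surgery relative to the surface framing. Lift it to $\tG_g$ by the one parameter group of transvections $D^t$. For any paths $p,p'$, the function $\delta(pD^tp')$ is affine in $t$. If it is not identically zero, then $\mu(pD^tp')$ is locally constant away from its zero, and jumps by $-2$ there.
\end{itemize}
The sign of the jump in (M3) is the same for all curves and paths, because the crossing form of a path of transvections is semidefinite.

Attach two pointed curves to a projective line carrying a new marked point. This defines a boundary stratum of $X_{g+h}$. Its punctured normal bundle $N_\#$ is a torus bundle over $X_g\times X_h$. A path in $N_\#$ over $(p,p')$ gives a path $p\#p'$ in $X_{g+h}$, whose splitting is the connected sum. The index is additive, so
\begin{equation}\label{eq.sum}
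z(p\#p')=z(p)+z(p'),\qquad\delta(p\#p')=\pm\delta(p)\delta(p').
\end{equation}

\subsection{Proof of theorem \ref{thm.rational}}

Let $f$ be a coefficient of degree $n$ of $\zeta$. Put $F=\delta^{3n+1}f$ where $\delta\neq0$, and $F=0$ elsewhere. We show in three steps that $F$ is regular.

\step{1}{For $p,p',D$ as in (M3), $F(pD^kp')$ is a polynomial in $k\in\Z$ of degree at most $4n+1$.}

Write $\delta_k$ and $\mu_k$ for the values on $pD^kp'$. We may assume that $\delta_k$ is not identically zero. Present $M_{pp'}$ by surgery on a link $L'$, and let $L$ be the union of $L'$ and the twisting curve, with its surface framing. For $k\neq0$ we apply \eqref{eq.BL} with a single meridian on that curve and $r=1/k$.

Let $\Lambda_k$ be the resulting matrix. The affine functions $k\det\Lambda_k$ and $\delta_k$ have the same absolute value at all nonzero integers, so they agree up to sign. Thus the entries of $\delta_k\Lambda_k^{-1}$ are affine in $k$.

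We claim that $\sign\Lambda_k-\sign k-\mu_k$ does not depend on $k$. Let $k$ be real. If the linking matrix of $L'$ is invertible, then up to a constant $\sign\Lambda_k=\sign(s+1/k)$, where $\delta_k$ is proportional to $sk+1$. The function $\sign(s+1/k)-\sign k$ has no jump at $k=0$, and jumps by $-2$ at the zero of $sk+1$ if there is one. If the linking matrix of $L'$ is singular, then $\det\Lambda_k$ is a nonzero constant. So $\sign\Lambda_k$ is constant, $\delta_k$ is proportional to $k$, and $-\sign k$ jumps by $-2$ at its zero. In both cases (M3) proves the claim.

It follows that the exponential factor in $\zeta(pD^kp')$ is $\exp\frac\theta{48}(k+2/k+\mathrm{const})$. The coefficients of the integrand are polynomials in $1/k$. A graph of degree $\le n$ has at most $3n$ edges, so its coefficient uses at most $3n$ entries of $\Lambda_k^{-1}$ at a time. Hence, for $k\neq0$, $F(pD^kp')$ is a Laurent polynomial in $k$ of degree at most $4n+1$. This includes a possible $k$ with $\delta_k=0$, since we have one factor of $\delta$ to spare.

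The same argument for $pD$ shows that $F(pD^kp')$ is a Laurent polynomial in $k-1$ for $k\neq1$. The two rational functions coincide, so they have no finite pole. This proves step 1.

\step{2}{$F$ is regular if $g\ge2$.}

Let $J\subset\Q\tG_g$ be the two-sided ideal of all $a$ such that $F(pa\gamma)=0$ for all $p\in\pi_{v,w}$ and $\gamma\in\tG_g=\pi_{v,v}$. Then $F$ is a matrix coefficient of the representation $Q=\Q\tG_g/J$, and it suffices to show that $Q$ is allowed.

By Massuyeau's theorem, $J$ contains $(I\T_g)^{2n+1}$. By (M2), it contains $(c-1)^{n+1}$ for the central generator $c$. The kernel of $\tG_g\to Sp_{2g}(\Z)$ is $\T_g\times\langle c\rangle$, so its augmentation ideal generates a nilpotent ideal $I\subset Q$. The algebra $Q/I$ is a quotient of the group algebra of $Sp_{2g}(\Z)$. By step 1, all transvections are unipotent in it.

By Tavgen's theorem \cite{Ta}, $Sp_{2g}(\Z)$ is a product of finitely many root subgroups. A short root element is a product of three commuting transvections or their inverses. So there are transvections $T_1,\dots,T_r$ such that every element has the form $T_1^{k_1}\cdots T_r^{k_r}$. Therefore $Q/I$ is finite dimensional. An ideal of finite codimension in a finitely generated algebra is finitely generated as a left ideal. Hence each $I^j/I^{j+1}$ is finite dimensional, and so is $Q$.

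A composition factor of $Q$ is a representation of $Sp_{2g}(\Z)$ in which transvections are unipotent. By \cite[section 16]{BMS} it agrees with an algebraic representation on a subgroup of finite index. Two unipotent matrices with a common positive power are equal. So the two representations agree on transvections, and therefore everywhere.

\step{3}{$F$ is regular if $g=1$.}

By \eqref{eq.sum}, $F(p)$ is a linear combination of regular functions of $p\#p_0$, for a fixed genus two splitting $p_0$ of $S^3$. An allowed representation of $\tG_3$, restricted to the subgroup supported on the first handle, has composition factors that are algebraic representations of $SL_2$. So the translates of $F$ span an allowed representation of $\tG_1$. \qed

\section{Hodge and Galois symmetries}\label{sec.pure}

\subsection{The symmetries}

Besides the $X_g$ we use the punctured normal bundles $N$ of their boundary strata, with components and branches labelled. Each $N$ is a torus bundle over a product of moduli spaces. Allowed local systems and completions are defined for $N$ by means of the symplectic groups of the components of the curve. A base point of $N$, tangential or not, is also one of $X_g$, and paths in $N$ give paths in $X_g$.

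By a \emph{symmetry} $\sigma$, with \emph{multiplier} $\chi\in\Bbbk^\times$, we mean one of the following.
\begin{itemize}
\item An element of $\mathrm{Gal}(\overline\Q/\Q)$. Here $\Bbbk=\Q_\ell$ and $\chi=\chi_\ell(\sigma)$.
\item A pair $(s,t)\in(\C^\times)^2$, which acts by $s^{-p}t^{-q}$ on the part $I^{p,q}$ of Deligne's bigrading of a mixed Hodge structure. Here $\Bbbk=\C$ and $\chi=st$.
\end{itemize}

The next proposition collects known facts, which are explained in the appendix.

\begin{proposition}\label{prop.sym}
A symmetry $\sigma$ acts by algebraic automorphisms on the completed path spaces over $\Bbbk$, with the following properties.
\begin{itemize}
\item[(a)] The action respects composition of paths. It commutes with the maps from paths in $N$ to paths in $X_g$. It also commutes with the maps induced by $\Q$-morphisms that respect base points and allowed local systems, such as $N_\#\to X_g\times X_h$ or a unit $N\to\Gm$.
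\item[(b)] On the homology of the curve, or of one of its components, $\sigma p$ acts as $\sigma_wp\,\sigma_v^{-1}$. Here $\sigma_v$ multiplies the intersection form by $\chi$, and acts by $\chi$ on vanishing cycles.
\item[(c)] In the first homology of $N$ or of $\Gm$, $\sigma$ multiplies by $\chi$ the loops around boundary divisors and the loops in torus fibres.
\item[(d)] Consider pure braids at the tangential base point given by a parenthesization. There are associators $\Phi,\Phi'$ over $\Bbbk$ whose Kontsevich integrals satisfy $Z_\Phi(\sigma\beta)=\psi^\chi Z_{\Phi'}(\beta)$ for all $\beta$.
\end{itemize}
\end{proposition}

Part (b) gives $\delta(\sigma p)=\chi^{-g}\delta(p)$. Fix $\sigma$. By theorem \ref{thm.rational} we can define, wherever $\delta(p)\ne0$, the \emph{defect}
\begin{equation}\label{eq.defect}
\Delta(p)=z(\sigma p)-\psi^\chi z(p).
\end{equation}
We have to show that $\Delta=0$. We will often use that an identity between rational functions which holds on actual paths also holds on the completion.

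\subsection{Invariance under handlebody groups}\label{sub.handle}

Let $N_0$ be the punctured normal bundle of the stratum of irreducible curves with $g$ nodes. Such a curve is a projective line, marked at $\infty$, with points $y_{2i-1}$ and $y_{2i}$ identified. We trivialize the $i$th normal line by $(y_{2i-1}-y_{2i})^2\,\partial_y\otimes\partial_y$. Together with the coordinate $\omega/\omega_0$, this gives
\begin{equation}\label{eq.N0}
N_0\cong M_{0,2g+1}\times\Gm^g\times\Gm .
\end{equation}

A degenerate base point becomes a base point of $N_0$ once we choose a labelled, oriented cut system among its vanishing cycles. Call a path between degenerate base points \emph{elementary} if it comes from $N_0$. Equivalently, its homeomorphism carries a cut system of vanishing cycles to another such system.

\begin{lemma}\label{lem.elem}
If $e\in\pi_{v,v'}$ extends to a homeomorphism $H_v\to H_{v'}$, then $e$ is a product of elementary paths.
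\end{lemma}

\begin{proof}
Choose cut systems of vanishing cycles at $v$ and $v'$, and pull the second back by $e$. We get two complete meridian systems of $H_v$. Any two such systems are related by disc slides and isotopies. So ours are joined by a sequence $\mathcal C_0,\dots,\mathcal C_r$ of cut systems which avoid the marked point, with consecutive systems disjoint. (Moving a curve across the marked point also replaces it by a disjoint curve.)

After parallel copies are deleted, $\mathcal C_{j-1}\cup\mathcal C_j$ is the system of vanishing cycles of a degenerate base point $v_j$. This factors $e$ through $v,v_1,\dots,v_r,v'$, and the successive factors match the cut systems $\mathcal C_0,\dots,\mathcal C_r$. A remaining central element can be absorbed in any factor.
\end{proof}

\begin{proposition}\label{prop.inv}
For $p\in\pi_{v,w}$, the defect $\Delta(p)$ depends only on the isomorphism class of the Heegaard splitting. It is additive under connected sum.
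\end{proposition}

\begin{proof}
Let $e$ be a path in $N_0$ between degenerate base points. The unit $(\omega/\omega_0)^2$ equals $1$ at both ends, and so has a winding number $\eta(e)$. By proposition \ref{prop.sym}(a) and (c), $\eta(\sigma e)=\chi\eta(e)$.

The number $\eta(e)$ counts the turns of the phase, and $M_{ep}=M_p$. So (M2) gives $z(ep)=z(p)+\kappa\,\eta(e)\theta$ with a universal constant $\kappa$. This identity extends to the completions. Hence
\[ z(\sigma(ep))=z(\sigma e\cdot\sigma p)=z(\sigma p)+\chi\kappa\,\eta(e)\theta . \]
Since $\theta$ has degree one, $\Delta(ep)=\Delta(p)$. In the same way $\Delta(pe)=\Delta(p)$. Two paths with isomorphic splittings differ, on the left and on the right, by paths which extend over the handlebodies. So lemma \ref{lem.elem} proves the first assertion. The second follows from \eqref{eq.sum} and proposition \ref{prop.sym}(a) for $N_\#$.
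\end{proof}

\subsection{Plat paths}

Take the base point $v$ of \eqref{eq.N0} given by the parenthesization $(\cdots((12)(34))(56)\cdots)$ and by the point $1$ in each torus factor. Its stable curve is a tree of lines with $g$ nodal tails of genus one. The $i$th tail corresponds to a one-holed torus $T_i\subset\Sigma_v$. It contains the nonseparating vanishing cycle $\alpha_i$, and a dual curve $\alpha_i^*$ made from the short arc between $y_{2i-1}$ and $y_{2i}$.

Smoothing the $g$ nonseparating nodes gives a second stratum through $v$. Its punctured normal bundle $N_1$ is a torus bundle over $(M_{1,1})^g$. Put
\[ E=\pi_1(N_1,v)\times\pi_1(N_0,v)\times\pi_1(N_1,v). \]
An element $e=(\gamma',\beta,\gamma)\in E$ defines the loop $p(e)=\gamma'\beta\gamma$ in $X_g$, which we call a \emph{plat path}.

Let $\gamma_i=\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$ be the matrix of $\gamma$ on $H_1(T_i)$ in the basis $\alpha_i,\alpha_i^*$, and use primes for $\gamma'$. Call $e$ \emph{generic} if $\delta(p(e))$ and all $c_i,c_i'$ are nonzero. For generic $e$ set
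\begin{equation}\label{eq.u}
u_i=\epsilon\Big(\frac{a_i}{c_i}+\frac{d_i'}{c_i'}\Big),\qquad
u_i'=\epsilon\Big(\frac{d_i}{c_i}+\frac{a_i'}{c_i'}\Big),
\end{equation}
where $\epsilon=\pm1$ is a universal sign, determined in the next proof.

By \eqref{eq.N0}, $\pi_1(N_0)$ is a quotient of the product of the pure braid group on $2g$ strands with $\Z^{g+1}$, compatibly with $\sigma$. We replace the middle factor of $E$ by this product.

\begin{lemma}\label{lem.plat}
The plat closure $L$ of $\beta$ has an integral framing, depending only on $\beta$, with the following property. For generic $e$, the manifold $M_{p(e)}$ is obtained by surgery on $L$ and on two meridians of each component, with
\[ r_i=\epsilon a_i/c_i,\qquad r_i'=\epsilon d_i'/c_i' \]
in the notation of \eqref{eq.BL}. The framing differs from the blackboard framing by a homomorphism in $\beta$. Every rational homology sphere occurs for some $g$ and some generic $e$, and $S^3$ occurs with $g=1$.
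\end{lemma}

\begin{proof}
Let $H^*$ be the handlebody which is a boundary sum of solid tori with meridians $\alpha_i^*$. It is the exterior of $g$ trivial arcs in a ball. Its boundary consists of a sphere with $2g$ holes and of $g$ annuli, whose cores $\alpha_i$ are meridians of the arcs.

Glue $H^*$ to $-H^*$ by $\beta$. Gluing the holed spheres gives the exterior of $L$. Gluing the annuli then fills each boundary torus along a longitude. These longitudes define the framing. It is zero for $\beta=1$, and its twisting relative to the blackboard framing adds when braids are stacked.

Now $M_{p(e)}=H'\cup_\beta(-H'')$, where $H'$ and $H''$ are the boundary sums of solid tori with meridians
\[ \gamma\alpha_i=a_i\alpha_i+c_i\alpha_i^*,\qquad \gamma'^{-1}\alpha_i=d_i'\alpha_i-c_i'\alpha_i^* . \]
(Twists on the separating vanishing cycles extend over all these handlebodies, so they play no role.) Both are obtained from $H^*$ by surgery on the cores of its solid tori. The $i$th core is a meridian of the $i$th arc, and its own meridian and longitude are $\alpha_i^*$ and $\alpha_i$. So the coefficient in $H'$ is $-\epsilon c_i/a_i$, which defines $\epsilon$. In $-H''$ the orientation is reversed, and the coefficient is $\epsilon(-c_i')/d_i'$. These are $-1/r_i$ and $-1/r_i'$.

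Taking $a_i=d_i'=0$ removes the meridians, and twists on the $\alpha_i$ change the framings at will. By Lickorish's theorem, every 3-manifold is surgery on the closure of a pure braid. Each component of that link has one minimum and one maximum, so the link is the plat closure of a pure braid. For $g=1$ we get $S^3$ from the unknot with framing $1$.
\end{proof}

\begin{proposition}\label{prop.plat}
$\Delta(p(e))=0$ for every generic $e\in E$.
\end{proposition}

\begin{proof}
By proposition \ref{prop.sym}(a), $\sigma$ acts on the completion of $E$, and $p(\sigma e)=\sigma p(e)$. We proceed in four steps.

\step{1}{A formula for $\zeta(p(e))$.}

Let $K(\beta)$ be the Kontsevich integral of the parenthesized braid, closed up by cups and caps that carry no diagram, and multiplied by the framing factors $e^{k_iC/2}$. Here $k_i$ is the homomorphism of lemma \ref{lem.plat}. Each component has one cup and one cap, so $Z(L)=\nu^{\otimes g}K(\beta)$.

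Substitute this in \eqref{eq.BL}. On each component the factors $\nu^2$ and $\Upsilon(\Omega^{-2})$ multiply to $\varpi^{-2}$. The resulting $\varpi^{-2g}$ cancels against the factors $\varpi^g$ in \eqref{eq.BL} and in \eqref{eq.zeta}. Using \eqref{eq.rad}, we obtain
\begin{equation}\label{eq.plat}
\zeta(p(e))=\exp\Big(\frac\theta{48}\Big(h(e)+\sum_i(u_i+u_i')\Big)\Big)\int G(e),
\end{equation}
where
\begin{align*}
G(e)&=K(\beta)\prod_i\Upsilon(\Omega_{x/c_i}\Omega_{x/c_i'})\,e^{u_iC/2},\\
h(e)&=3\sign\Lambda-3\mu(p(e))-\epsilon\sum_i\big(R(\gamma_i)+R(\gamma_i')\big).
\end{align*}
A coefficient of $\int G(e)$ is a polynomial in finitely many coefficients of the Kontsevich integral of $\beta$, in $k_i$, $u_i$, $1/c_i$, $1/c_i'$, and in the entries of $\Lambda^{-1}$. So it is a rational function on the completion of $E$, given by the same formula at all generic points.

\step{2}{$G(\sigma e)=\psi^\chi G(e)$, and $\sigma$ multiplies $u_i$ and $u_i'$ by $\chi$.}

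By proposition \ref{prop.sym}(b), $\sigma$ conjugates $\gamma_i$ and $\gamma_i'$ by the same matrix $\left(\begin{smallmatrix}\chi&\kappa_i\\0&1\end{smallmatrix}\right)$. This has the effect
\[ \frac1c\mapsto\frac\chi c,\qquad\frac ac\mapsto\chi\frac ac+\kappa_i,\qquad\frac dc\mapsto\chi\frac dc-\kappa_i . \]
The constants $\kappa_i$ cancel in \eqref{eq.u}. So $u_i$, $u_i'$, $1/c_i$ and $1/c_i'$ are all multiplied by $\chi$.

Next, $H_1(E;\Q)$ is spanned by loops as in proposition \ref{prop.sym}(c), because $H_1(M_{1,1};\Q)=0$. Therefore
\begin{equation}\label{eq.hom}
\eta(\sigma e)=\chi\,\eta(e)\quad\text{for every homomorphism }\eta:E\to\Q .
\end{equation}
This applies to the $k_i$. By Le and Murakami \cite{LM}, $Z(L)$ and $\nu$ do not depend on the associator, and so neither does $K(\beta)$. Now proposition \ref{prop.sym}(d) gives $K(\sigma\beta)=\psi^\chi K(\beta)$, which completes the step.

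\step{3}{$h$ is the sum of a constant and a homomorphism.}

By theorem \ref{thm.rational} and the degree one part of \eqref{eq.plat}, $h$ is a rational function on the completion of $E$. It is defined on some algebraic quotient, which is a connected group. Since $\mu$ and $R$ are quasimorphisms and $|\sign\Lambda|\le g$, the integer $h(ee')-h(e)-h(e')$ is bounded. The pairs in $E\times E$ for which it is defined are Zariski dense. A rational function on an irreducible variety which takes finitely many values on a dense set is constant. Call this constant $-h_0$. Then $h-h_0$ is additive on a dense open set, so it is a homomorphism.

\step{4}{Conclusion.}

By \eqref{eq.scale}, \eqref{eq.hom} and steps 1 to 3,
\[ \Delta(p(e))=(1-\chi)h_0\,\theta/48 \]
for all generic $e$. The inverse of a generic plat path is again one. In degree one we have $z(p^{-1})=-z(p)$, since $M_{p^{-1}}=-M_p$. So in degree one $\Delta(p^{-1})=-\Delta(p)$, and the constant must be zero.
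\end{proof}

\subsection{Proof of theorem \ref{thm.pure}}

By lemma \ref{lem.plat} and proposition \ref{prop.plat}, $\Delta$ vanishes on the genus one splitting of $S^3$. So by proposition \ref{prop.inv} it is unchanged by stabilization. The Reidemeister--Singer theorem then shows that $\Delta(p)$ depends only on the manifold $M_p$.

Every rational homology sphere comes from a generic plat path. Hence $\Delta$ vanishes on all actual paths with $\delta\neq0$, and by density it vanishes identically. That is,
\begin{equation}\label{eq.main}
z(\sigma p)=\psi^\chi z(p),\qquad\zeta(\sigma p)=\psi^\chi\zeta(p).
\end{equation}
For Galois symmetries this is part (b). For the symmetries $(s,t)$ it says that $f\in I^{n,n}$. Since $f$ is rational, it spans a copy of $\Q(-n)$, which is part (a). \qed

\section{Double cosets}\label{sec.cosets}

\subsection{Proof of theorem \ref{thm.all}}

Theorem \ref{thm.rational}, equation \eqref{eq.sum} and Massuyeau's theorem show that the coefficients of $z$ lie in $\cI$. For them, $\bar f$ is the corresponding coefficient of $\log Z$. An additive finite type invariant kills $1$ and the square of the augmentation ideal of $\widehat\M\cong\A$. So it is $\lambda(\log Z)$ for a unique $\lambda\in\bigoplus_n\cP_n^*$. It remains to show that every $f\in\cI$ is a combination of $g$ and coefficients of $z$.

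We will use that, for $g\ge3$, $\T_g$ is Zariski dense in the kernel $\mathcal U$ of $P_{v,v}\to Sp_{2g}$. This holds because relative completion is right exact and the relative completion of $\tG_g/\T_g$ is $Sp_{2g}$, see \cite[section 3]{H3}. Note that $\mathcal U$ contains the central generator of $\tG_g$.

\step{1}{We may assume that $\bar f=0$.}

The genus one splitting of $S^3$ occurs with every odd index, so the path $p_0$ in the definition of $\bar f$ exists. Let $(p',p_0')$ be a second choice. Then $p\#p_0'$ and $p'\#p_0$ are splittings of the same manifold with the same genus and index. They become isomorphic after a common stabilization, so $f(p)+f(p_0')=f(p')+f(p_0)$. Thus $\bar f$ is well defined and additive.

Since $\bar f(M_{p_0t})=f(p_0t)-f(p_0)$ for $t\in\T_g$, the invariant $\bar f$ kills the images of $(I\T_{g,1})^m$ for all $g$. By section \ref{sub.fti} it has finite type. Now subtract the corresponding coefficient of $z$.

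\step{2}{We may assume that $f(p)=0$ whenever $\delta(p)=\pm1$.}

On splittings of $S^3$, $f$ depends only on $g$ and $\mu$, and is additive. So it has the form $ag+b\mu$. As $\bar f=0$, the same formula holds for all integral homology spheres. For $g\geq3$, $f$ is constant on $p_0\T_g$ and hence on $p_0\,\mathcal U$. The central generator changes $\mu$, so $b=0$. Now subtract $ag$.

\step{3}{$f=0$.}

In bases adapted to $L_v$ and $L_w$, a symplectic matrix with $\delta=\pm1$ has the form
\begin{equation}\label{eq.cell}
\begin{pmatrix}1&B\\0&1\end{pmatrix}\begin{pmatrix}0&-{}^tA^{-1}\\A&0\end{pmatrix}\begin{pmatrix}1&B'\\0&1\end{pmatrix},
\end{equation}
with $B,B'$ symmetric and $\det A=\pm1$. Integer matrices are Zariski dense among these. So for $g\ge3$, $f$ vanishes at all complex points of $P_{v,w}$ with $\delta=\pm1$.

Given a complex point $p$ with $\delta(p)\neq0$, take a point $p'$ of genus two with $\delta(p')=1/\delta(p)$. Additivity gives $f(p)=-f(p')$. Hence $f=k(\delta)$ for an even function $k$ which does not depend on $g$, $v$ or $w$. Restricting to a line $pD^t$ shows that $k$ is rational. Since $k(st)=k(s)+k(t)$, it is zero. \qed

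\subsection{Proof of corollary \ref{cor.hodge}}

Give $\cI$ the structure $\Q(0)\oplus\bigoplus_n\cP_n^*\otimes\Q(-n)$ provided by theorem \ref{thm.all}. By theorem \ref{thm.pure}(a), the maps to the rings $\cO(P_{v,w})[1/\delta]$ are morphisms. They are jointly injective, and morphisms of mixed Hodge structures are strict. So no other structure has this property. By Le's theorem, the algebra of finite type invariants is the symmetric algebra on the coefficients of $\log Z$. The remaining assertions follow by duality. \qed

\subsection{Proof of theorem \ref{thm.cosets}}

We use two results of Habiro \cite[section 8]{Hb}; see also \cite{Ma1,CHM}.
\begin{itemize}
\item A homology sphere is $Y_m$-equivalent to $S^3$ if and only if it is $S^3_t$ with $t\in(\T_{g,1})_m$ for some $g$.
\item These manifolds modulo $Y_{m+1}$-equivalence form an abelian group, and $t\mapsto S^3_t$ is a homomorphism to it. The LMO invariant identifies its rationalization with $\cP_{m/2}$, which is read as $0$ for odd $m$.
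\end{itemize}

Let $U^m$ and $L^m_\pm$ be the direct limits of the groups of $\Bbbk$-points. Let $\phi$ be the polynomial extension to $U^m$ of $\log Z(S^3_t)$ in degrees $\le m/2$. It is constant on double cosets. It is also invariant under conjugation by the Goeritz group, which consists of the mapping classes that extend over both handlebodies.

We use induction on $m$, the case $m=0$ being trivial. The kernel $V$ of $U^m\to U^{m-1}$ is a central vector group. We have $\phi(x\xi)=\phi(x)+\phi(\xi)$ for $\xi\in V$, and $\phi$ maps $V$ linearly onto $\cP_{m/2}\otimes\Bbbk$. This proves surjectivity. Let $V^0$ be the kernel of $\phi$ on $V$, and put
\[ V_x=\{\xi\in V:\ x\xi\in L^m_+xL^m_-\}\subseteq V^0 . \]
This is a linear subspace, being the image of the group $\{(l,l'):lxl'^{-1}\in xV\}$ under a homomorphism of unipotent groups. Since $V$ is central, $V_x$ depends only on the double coset of $x$ in $U^{m-1}$. By induction, injectivity follows once $V_x=V^0$ for all $x$.

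First let $x=1$. The space $V^0$ is spanned by elements $t\in(\T_{g,1})_m$ with $S^3_t\cong S^3_{t'}$ for some $t'\in(\T_{g',1})_{m+1}$. After stabilization, $t=h_+t'h_-$, where $h_\pm$ extends over $H_\pm$. On homology $h_+=h_-^{-1}$, so $h_+$ preserves both Lagrangians. As in \cite{P}, choose a Goeritz element $e$ with the same action on homology. Then
\[ t=(h_+e^{-1})(et'e^{-1})(eh_-), \]
and the outer factors lie in the Torelli group. So $t\in V_1$.

Now let $x$ be arbitrary and $\xi\in V^0$. Write $\xi=l_+l_-$, and suppose that $x$, $l_+$ and $l_-$ all come from genus $g$. Let $e$ be a Goeritz element of genus $2g$ which moves the first $g$ handles onto the last $g$, and put $y=exe^{-1}$. Then $y$ commutes with $l_+$, so $y\xi=l_+yl_-$ and $\xi\in V_y$. But $\phi(y)=\phi(x)$, so by induction $x$ and $y$ have the same double coset in $U^{m-1}$. Hence $\xi\in V_x$. \qed

\section{Adams operations on homology spheres}\label{sec.adams}

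\subsection{Profinite paths}

Fix $g\ge3$ and a degenerate base point $v$. An allowed representation of the finitely generated group $\tG_g$ preserves a lattice. So it extends continuously to the profinite completion $\widehat\Gamma_g$, which is the geometric \'etale fundamental group of $X_g$. Thus $\delta$ extends to a map $\widehat\Gamma_g\to\widehat\Z$. Where $\delta$ is a unit, $z$ extends $\ell$-adically continuously and satisfies \eqref{eq.main}.

\begin{lemma}\label{lem.prof}
\begin{itemize}
\item[(a)] The closure of $\T_g$ in $\widehat\Gamma_g$ is Galois stable.
\item[(b)] Every $r\in\widehat\Gamma_g$ with $\delta(r)=\pm1$ is a limit of elements of $\tG_g$ with $\delta=\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\tG_g/\T_g$ is the fundamental group of the moduli stack of principally polarized abelian varieties with a volume form. The Jacobian map from $X_g$ to this stack is defined over $\Q$. The closure of $\T_g$ is the kernel of the induced map of \'etale fundamental groups, which proves (a).

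For (b), write the image of $r$ in $Sp_{2g}(\widehat\Z)$ in the form \eqref{eq.cell}. Each of $A$, $B$ and $B'$ can be approximated by an integer matrix of the same kind. By the congruence subgroup property \cite{BMS}, the kernel of $\widehat\Gamma_g\to Sp_{2g}(\widehat\Z)$ is the closure of the kernel of $\tG_g\to Sp_{2g}(\Z)$. Multiplying by elements of the latter does not change $\delta$.
\end{proof}

\subsection{Proof of theorem \ref{thm.adams}}

Let $\mathcal S$ be the closure in $\prod_n\cP_n\otimes\Q_\ell$ of the set of values of $\log Z$ on integral homology spheres. It is closed under addition, and it is a group because $-x=\lim_j(\ell^j-1)x$. We must show that $\psi^u\log Z(M)\in\mathcal S$.

Write $M=M_{p_0t}$, where $p_0\in\tG_g$ is a splitting of $S^3$ and $t\in\T_g$. Choose $\sigma$ with $\chi_\ell(\sigma)=u$. By \eqref{eq.main},
\[ \psi^u\log Z(M)=\psi^u\big(z(p_0t)-z(p_0)\big)=z(\sigma p_0\cdot\sigma t)-z(\sigma p_0). \]
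By lemma \ref{lem.prof}(a), it is enough to show that $z(\sigma p_0\cdot s)-z(\sigma p_0)\in\mathcal S$ for all $s\in\T_g$.

Let $r=\sigma p_0\,\#\,\sigma^{-1}p_0\in\widehat\Gamma_{2g}$. The cyclotomic factors in $\delta$ cancel, so $\delta(r)=\pm1$. Let $s'\in\T_{2g}$ be an extension of $s$ by the identity. By \eqref{eq.sum} and continuity, the difference in question equals $z(rs')-z(r)$. By lemma \ref{lem.prof}(b), $r$ is a limit of elements $r_k\in\tG_{2g}$ with $\delta(r_k)=\pm1$. For these,
\[ z(r_ks')-z(r_k)=\log Z(M_{r_ks'})-\log Z(M_{r_k})\in\mathcal S . \]
This proves the first assertion. For the second, note that $\sum_nu^nf_n(M)=\lim_jf(M_j)$. \qed

\section{Appendix}

\subsection{Remarks on proposition \ref{prop.sym}}

Let $X$ be one of the spaces in section \ref{sec.pure}. The local monodromies along its boundary are Dehn twists, so they are unipotent in every allowed local system. For both kinds of symmetry the action is given by
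\begin{equation}\label{eq.action}
\sigma p=\sigma_w\circ p\circ\sigma_v^{-1}.
\end{equation}

In the Galois case this is the usual action on \'etale paths between rational tangential base points \cite{De,IN}. The ring $\cO(P_{v,w})\otimes\Q_\ell$ is the ring of matrix coefficients of allowed $\ell$-adic local systems, so it is stable under this action; see \cite{H3,HM}. Compatibility with $N\to X_g$ follows from Abhyankar's lemma, which specializes coverings of $X_g$ to coverings of $N$ over $\Q$.

In the Hodge case we use Hain's theorem \cite{H2} in its Tannakian form \cite{DE,J}. Consider the admissible variations of mixed Hodge structure on $X$ whose local system is allowed. Every allowed local system is a subquotient of such a variation. Moreover $P_{v,w}$ is the scheme of those tensor isomorphisms between the fibre functors at $v$ and at $w$ which are the identity on constant variations. The fibre at a tangential base point carries the limit mixed Hodge structure \cite{Ka}. Deligne's bigrading is functorial and multiplicative, so $(s,t)$ defines tensor automorphisms $\sigma_v$ and $\sigma_w$ of the fibre functors, and they agree on constant variations. Hence \eqref{eq.action} is a point of $P_{v,w}$. This is the action attached to the bigrading of $\cO(P_{v,w})$.

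Formula \eqref{eq.action} is compatible with every tensor functor between categories of variations that preserves the limit structures. Pullback is such a functor. So is passage to the nilpotent orbit along a stratum, which takes admissible variations on $X_g$ to admissible variations on $N$ with the same limits at deeper strata \cite{Ka,Sa}. This gives part (a).

Parts (b) and (c) hold in both cases because the intersection form takes values in $\Q(1)$, and because a vanishing cycle, like a loop in $\Gm$, spans a copy of $\Q(1)$.

For part (d) in the Galois case, $\sigma$ acts on parenthesized braids through an element of the Grothendieck--Teichm\"uller group with multiplier $\chi$. Such an element takes an associator to the rescaling by $\chi$ of another associator \cite{Dr,Fr}. In the Hodge case we take both $\Phi$ and $\Phi'$ to be the Knizhnik--Zamolodchikov associator. The coefficients of degree $d$ of $Z_\Phi(\beta)$ are then regularized iterated integrals of $d$ logarithmic forms. These lie in $F^d\cap W_{2d}$, which is $I^{d,d}$ for a structure of Tate type \cite{De}.

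\end{document}
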